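\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper,hmarginratio={1:1}]{geometry}
\numberwithin{equation}{section}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Modal expansions in general waveguides]{Convergence and completeness of modal expansions in general acoustic and elastic waveguides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a real self-adjoint second-order elliptic operator on a cylindrical end, either scalar or that of anisotropic elasticity. After almost every small analytic perturbation of the coefficients the outgoing modes are complete, and beyond a fixed distance every exponentially bounded solution is the sum of its modal series, grouped in dyadic blocks. No angle condition of Keldysh type is imposed. In the scalar case this holds at all frequencies simultaneously. The perturbation cannot be omitted in general: in every dimension $d\ge5$ we construct a scalar waveguide with analytic boundary and coefficients which, at every frequency, has incomplete modes and a solution of Gaussian decay.
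\end{abstract}

\maketitle

\section{Introduction}
Let $(0,\infty)\times G\subseteq\RR^d$ be the cylindrical end of a waveguide, and let $A$ be a self-adjoint elliptic operator whose coefficients do not depend on the axial variable $y$. Radiation conditions, scattering matrices and resonances are described by the modes of $A$, which are the solutions $e^{i\xi y}v(z)$ of $Au=\omega^2u$ together with their Jordan chains. Froehly \cite{Fr} uses this description to study resonances created by a small Neumann window for general second-order operators. He points out that much less is known for such operators than for the Laplacian, where the variables separate. The general theory gives an \emph{asymptotic} expansion of a solution in modes, cf.\ \cite{AN,NP} and \cite[Section 3.2]{Fr}. It does not say whether the expansion converges, whether it determines the solution, or whether the modes are complete. These are the properties on which mode matching and modal Dirichlet-to-Neumann maps rest.

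The completeness question goes back to Keldysh \cite{Ke} and to Agmon and Nirenberg \cite{AN}. The wave numbers $\xi$ are the eigenvalues of a quadratic pencil whose inverse is meromorphic of order $d-1$. The classical proof therefore needs rays, less than $\pi/(d-1)$ apart, on which the inverse is under control. This suffices in the plane, cf.\ \cite{Ki,Ak} for Lamb modes. For $d\ge3$ it restricts the anisotropy. For example, for a tube in $\RR^3$ of outer radius $\rho$ twisted at the rate $\beta$, ellipticity provides the rays if $\beta\rho<1$. For self-adjoint pencils, the outgoing half of the modes and elastic half-cylinders we refer to \cite{KO,KS,SS,Bo} and to the survey \cite{Sh}. In general this theory gives Abel--Lidskii summability of the series and not convergence. In the opposite direction, there are elliptic operators with complex coefficients and no eigenfunctions \cite{Se}, and real equations with $y$-dependent coefficients whose solutions decay super-exponentially \cite{KLP}. For real symmetric $y$-independent coefficients with unrestricted anisotropy and $d\ge3$ we know of neither a general completeness theorem nor a counterexample.

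The purpose of this article is to give both. We prove convergence and completeness for almost every waveguide, including three-dimensional elastic beams of arbitrary anisotropy. We also show that both properties can fail within the class of operators considered in \cite{Fr}.

The positive result rests on a bound $e^{C|\xi|}$ for the inverse pencil, where determinants give about $e^{C|\xi|^{d-1}}$. That random perturbations improve non-self-adjoint resolvents is known from the work of Hager \cite{Ha} and Sj\"ostrand \cite{Sj}, and the averaging step below is in the spirit of Wegner \cite{We}. The multiplicative perturbations in \cite{Sj} require a scalar operator which equals its transpose, and our pencil has no such symmetry. We use instead that a very large Green's function $k(z,z')$ is essentially analytic. Then $k(z,z')$ and $k(z',z)$ are large at common points, and this forces a zero of a perturbation determinant very close to the origin. The counterexample comes from a rapidly decaying solution of $\Delta U=s^2U$ in a half-plane, which we wrap around the Heisenberg nilmanifold by the Weil--Brezin transform.

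\section{Statement of the problem and results}
Let $d\ge2$, $n=d-1$, and let $G\subseteq\RR^n$ be a bounded connected open set with real-analytic boundary. We write $x=(y,z)\in\RR\times G$ and consider the form
\begin{equation}\label{eq:form}
\mathfrak a[u,v]=\int\scal{\mathbf a(z)Du}{Dv}+a(z)\scal uv\;\dd x
\end{equation}
in two cases.
\begin{itemize}
\item[(S)] \emph{The scalar case:} $u$ is scalar and $Du=\nabla u$.
\item[(E)] \emph{The elastic case:} $d=3$, $u$ has values in $\CC^3$, $a=0$, and $Du=\frac12(\nabla u+\nabla u^T)$ is regarded as a vector in $\CC^6$.
\end{itemize}
The matrix $\mathbf a$ is real, symmetric and positive definite on $\overline G$, and $a$ is real. Let $V$ be $H^1_0(G)$ or $H^1(G)$, with the $H^1$-norm. These choices correspond to Dirichlet and to Neumann (traction-free) conditions. For $\omega\ge0$ and an interval $I$, a \emph{solution} on $I\times G$ is a function $u\in L_{2,\mathrm{loc}}(I;V)\cap H^1_{\mathrm{loc}}(I;L_2(G))$ with $\mathfrak a[u,\varphi]=\omega^2\scal u\varphi$ for all $\varphi\in C_c^\infty(I;V)$.

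We put $D(\xi)v=e^{-i\xi y}D(e^{i\xi y}v)$ and define the pencil $P(\xi)=P(\xi,\omega)$ from $V$ to its antidual $V'$ by
\[
\scal{P(\xi)v}{w}=\int_G\scal{\mathbf aD(\xi)v}{D(\bar\xi)w}+(a-\omega^2)\scal vw\;\dd z .
\]
It is quadratic in $\xi$, and $P(\xi)^*=P(\bar\xi)$. Let $\Xi$ be the set of $\xi$ for which it is not invertible. A \emph{mode} with wave number $\xi\in\Xi$ is a solution $U$ such that $e^{-i\xi y}U$ is a polynomial in $y$. Its \emph{trace} is $U(0,\cdot)$.

For real $\xi$ the self-adjoint operators in $L_2(G)$ given by $P(\xi,0)$ have real-analytic eigenvalues $\mu_k(\xi)$ and eigenprojections $\Pi_k(\xi)$, cf.\ \cite[Chapter VII]{Ka}. As in \cite{Fr}, we call $\omega$ a \emph{threshold} if $\mu_k(\xi)=\omega^2$ and $\mu_k'(\xi)=0$ for some $k$ and some real $\xi$. If $\omega$ is not a threshold, the \emph{outgoing} modes are those with $\Im\xi>0$, together with the waves $e^{i\xi y}v$ for which $\mu_k(\xi)=\omega^2$, $\mu_k'(\xi)>0$ and $v\in\operatorname{ran}\Pi_k(\xi)$.

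We are interested in the following properties of a waveguide at the frequency $\omega$.
\begin{itemize}
\item[(M1)] \emph{Convergence.} There are $y_0$, $j_0$ and $R_j\in[2^j,2^{j+1}]$, $j\ge j_0$, with the following property. Let $u$ be a solution on $(0,\infty)\times G$ with $e^{-\beta y}u\in H^1$ for some $\beta$. Then there are modes $U_\xi$, $\xi\in\Xi$, of which only finitely many with $\Im\xi\le0$ are non-zero, such that for $y\ge y_0$ and $j\ge j_0$
\[
\Big\|u-\sum_{\Im\xi<R_j}U_\xi\Big\|_{H^1((y,\infty)\times G)}\le e^{-R_j(y-y_0)}\|u\|_{H^1((0,1)\times G)} .
\]
\item[(M2)] \emph{Uniqueness.} A solution on $(0,\infty)\times G$ with $e^{\beta y}u\in H^1$ for all $\beta$ vanishes.
\item[(M3)] \emph{Completeness.} The traces of the modes with $\Im\xi\ge0$ span a dense subspace of $L_2(G)$. If $\omega$ is not a threshold, so do the traces of the outgoing modes.
\end{itemize}
Note that (M1) applies to the scattering solutions and trapped modes of every domain having this end, whatever its bounded part may be.

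\medskip
\paragraph{\bf 1st Result (almost every waveguide):}
Let $\mathbf a$ and $a$ be real-analytic on $\overline G$, and put $r=2\max_{\overline G}|z|$. Let $\mathcal E$ be the standard basis of the real symmetric matrices of the size of $\mathbf a$. We consider
\begin{equation}\label{eq:random}
\mathbf a_\theta=\mathbf a+\varepsilon\sum_{\alpha\in\NN_0^n}\sum_{E\in\mathcal E}\theta_{\alpha,E}\,(z/r)^\alpha E,\qquad
a_\theta=a+\varepsilon\sum_{\alpha\in\NN_0^n}\theta_\alpha\,(z/r)^\alpha ,
\end{equation}
except that we keep $a_\theta=0$ in case (E). The components of $\theta$ are independent and uniformly distributed in $[-1,1]$. The number $\varepsilon>0$ is arbitrary, subject to $\mathbf a_\theta\ge\mathbf a/2$ for all $\theta$.

\begin{theorem}\label{th:main}
In case (S), for almost every $\theta$ the properties (M1)--(M3) hold at every $\omega\ge0$. In case (E), for every $\omega\ge0$ they hold for almost every $\theta$, and for almost every $\theta$ they hold at $\omega=0$ and at almost every $\omega>0$.
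\end{theorem}

\begin{theorem}\label{th:baire}
In case (S) there is a residual set of coefficients in $C^\infty(\overline G)$ for which (M2) and (M3) hold at every $\omega\ge0$. In case (E) there is such a set for each fixed $\omega\ge0$.
\end{theorem}

\paragraph{\bf 2nd Result (an exceptional waveguide):}
\begin{theorem}\label{th:example}
Let $d\ge5$. There are a cross-section $G$ as above, a real-analytic matrix $\mathbf a$ and $c>0$ such that the following holds in case (S) with $a=0$, for both boundary conditions and every $\omega\ge0$.
\begin{enumerate}
\item There is a solution $u\neq0$ on $\RR\times G$ with $|u|+|\nabla u|\le Ce^{-cy^2}$ for $y\ge0$.
\item The closed span of the traces of all modes with $\Im\xi\ge0$ has infinite codimension in $L_2(G)$.
\end{enumerate}
In particular (M1), (M2) and (M3) all fail.
\end{theorem}

We do not know whether exceptional coefficients exist for $d=3,4$, nor whether exceptional frequencies occur for typical $\theta$ in case (E). Theorem \ref{th:main} does not decide the question for an individual operator, such as a given homogeneous crystal.

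\section{The operator pencil}
In Sections 3 and 4 we fix $\omega_0$ and let $0\le\omega\le\omega_0$. The coefficients are those in \eqref{eq:random}. The letters $c,C$ denote positive constants which may change from line to line. They may depend on $G$, $\mathbf a$, $a$, $\varepsilon$ and $\omega_0$, but not on $\theta$, $\omega$, $\xi$ or the parameters $R,M\ge2$ below. Norms of functions without a subscript are $L_2$-norms, and $\|P(\xi)^{-1}\|$ is the norm from $V'$ to $V$.

\subsection{Elementary estimates}
We have $D(\xi)=D(0)+i\xi D_1$ with a constant matrix $D_1$, and hence
\[
\Re\scal{\mathbf aD(\xi)v}{D(\bar\xi)v}=\scal{\mathbf aD(\Re\xi)v}{D(\Re\xi)v}-|\Im\xi|^2\scal{\mathbf aD_1v}{D_1v}.
\]
In case (E) we apply Korn's inequality on $(0,1)\times G$ to $e^{iy\Re\xi}v$. In both cases we obtain
\begin{equation}\label{eq:garding}
\Re\scal{P(\xi)v}{v}\ge c\big(\|v\|_V^2+|\Re\xi|^2\|v\|^2\big)-C(1+|\Im\xi|^2)\|v\|^2 .
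\end{equation}
Thus there is $\Lambda\ge1$ such that $P(\xi)$ is invertible and
\begin{equation}\label{eq:sector}
\Re\scal{P(\xi)v}{v}\ge c\big(\|v\|_V^2+|\xi|^2\|v\|^2\big)\qquad\text{for }|\Re\xi|\ge\Lambda(1+|\Im\xi|).
\end{equation}

\begin{lemma}\label{lem:count}
For $|\xi|\le R$ we have $\|P(\xi)v\|_{V'}\ge c\|v\|_V$ on a closed subspace of codimension $N=N(R)\le CR^n$. The function $P(\cdot)^{-1}$ is meromorphic, and $\Xi$ has at most $CR^n\log R$ points with $|\xi|\le R$.
\end{lemma}
\begin{proof}
Let $\Pi$ be the projection onto the first $N$ eigenfunctions of the Laplacian with form domain $V$. By \eqref{eq:garding} and Weyl's law we may choose $N\le CR^n$ and $\lambda=CR^2$ such that $P_1=P(\xi)+\lambda\Pi$ satisfies $\Re\scal{P_1v}{v}\ge c\|v\|_V^2$ for $|\xi|\le R$. This gives the first assertion on $\ker\Pi$.

The points of $\Xi$ in this disc are the zeros of $\Delta(\xi)=\det(I-\lambda\Pi P_1^{-1}\Pi)$, and $|\Delta|\le(CR^2)^N$. For large $R$ we also have
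\[
|\Delta(\Lambda)|^{-1}=|\det(I+\lambda\Pi P(\Lambda)^{-1}\Pi)|\le(CR^2)^N .
\]
The analytic Fredholm theorem gives meromorphy. Jensen's formula with centre $\Lambda$ bounds the number of zeros in $|\xi|\le R/8$ by $CN\log R$, and it remains to replace $R$ by $8R$.
\end{proof}

\subsection{Approximation by analytic functions}
We use three known facts. The first is analytic regularity up to the boundary for coercive problems, cf.\ \cite{MN} and \cite[Section 2.7]{CDN}. The constants in these estimates depend on the coefficients only through the coercivity constants and the bounds for their holomorphic extensions, which are uniform in $\theta$.
\begin{itemize}
\item[(A1)] For $h>0$ there are a complex neighbourhood $\mathcal O$ of $\overline G$ and $C$ with the following property. If $U\in H^1((-h,h)\times G)$ is a solution and $|y|\le h/2$, then $U(y,\cdot)$ extends holomorphically to $\mathcal O$ and is bounded there by $C\|U\|_{H^1}$.
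\end{itemize}
For the other two let $\Omega\subseteq\RR^k$ be bounded, open and connected. Let $f$ be holomorphic with $|f|\le1$ in a fixed complex neighbourhood of $\overline\Omega$. The constants do not depend on $f$.
\begin{itemize}
\item[(A2)] There are $C,\gamma>0$ with $\sup_\Omega|f|\le C(\sup_F|f|)^\gamma$ for all measurable $F\subseteq\Omega$ with $|F|\ge|\Omega|/3$.
\item[(A3)] For each $L$ there is a polynomial $p$ of degree at most $L$ with $\sup_\Omega|f-p|\le Ce^{-cL}$.
\end{itemize}
For balls and sets of any fixed positive measure, (A2) is proved in \cite{Ve}, cf.\ also \cite{AEWZ}. The general case follows by a finite chain of balls. Assertion (A3) is the Bernstein--Walsh theorem \cite{Si}, since compact subsets of $\RR^k$ are polynomially convex.

In the next lemma we return from the pencil to the cylinder, a device familiar from \cite{JL}.

\begin{lemma}\label{lem:approx}
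There is a complex neighbourhood $\mathcal O$ of $\overline G$ such that for $|\xi|\le R$ and $v\in V$ there is $\tilde v\in V$, holomorphic in $\mathcal O$, with
\[
\sup_{\mathcal O}|\tilde v|\le e^{CR}\|v\|_V,\qquad\|v-\tilde v\|_V\le e^{CR}\|P(\xi)v\|_{V'} .
\]
\end{lemma}
\begin{proof}
Let $\mathcal H$ be the closure of $C_c^\infty((-h,h);V)$ in $H^1$. We use \eqref{eq:garding} for real $\xi$, the Fourier transform in $y$ and the inequality $\|\varphi\|\le2h\|\partial_y\varphi\|$. They show that $\mathfrak a-\omega^2$ is coercive on $\mathcal H$ for some fixed small $h$. We have
\[
(\mathfrak a-\omega^2)[e^{i\xi y}v,\varphi]=\int e^{i\xi y}\scal{P(\xi)v}{\varphi(y)}\,\dd y,\qquad\varphi\in\mathcal H .
\]
By the Lax--Milgram lemma there is $w\in\mathcal H$ with $\|w\|_{H^1}\le e^{CR}\|P(\xi)v\|_{V'}$ such that $U=e^{i\xi y}v-w$ is a solution. Since $\|P(\xi)\|\le CR^2$, we have $\|U\|_{H^1}\le e^{CR}\|v\|_V$. We put $\tilde v=h^{-1}\int_{-h/2}^{h/2}e^{-i\xi y}U(y,\cdot)\,\dd y$ and apply (A1).
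\end{proof}

\section{An exponential bound for the inverse pencil}
\subsection{The singular part of the inverse}
In case (E) we put $J(\xi)=D(\xi)$ and $\mathcal E_0=\mathcal E$. In case (S) we put $J(\xi)v=v$ and $\mathcal E_0=\{1\}$. Thus $J(\xi):V\to L_2$ has norm at most $CR$ for $|\xi|\le R$. The proof of the following lemma is given in the appendix.

\begin{lemma}\label{lem:obs}
For $1\le|\xi|\le R$ we have $\|v\|_V\le CR\,(\|J(\xi)v\|+\|P(\xi)v\|_{V'})$.
\end{lemma}

In this subsection we assume that $P=P(\xi)$ is invertible and that
\begin{equation}\label{eq:large}
1\le|\xi|\le R,\qquad M\le\|P^{-1}\|\le8M,\qquad M\ge e^{C_1R}.
\end{equation}
The constant $C_1$ is taken sufficiently large, and no other constant in this subsection depends on it. Let
\[
\Gamma=J(\xi)P^{-1}J(\bar\xi)^*:L_2\to L_2 .
\]

\begin{lemma}\label{lem:split}
We have $\Gamma=K+B$ with $\|B\|\le e^{CR}$, $\operatorname{rank}K\le N$ and $\|K\|\ge Me^{-CR}$. The integral kernel $k(z,z')$ of $K$ extends holomorphically to a fixed complex neighbourhood of $\overline G\times\overline G$, where $|k|\le Me^{CR}$.
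\end{lemma}
\begin{proof}
Identify $V'$ with $V$ by the Riesz isomorphism. By Lemma \ref{lem:count} the spectrum of $|P|$ below some $c>0$ consists of at most $N$ eigenvalues $1/s_j$, and $s_j\le8M$. The polar decomposition yields unit vectors $e_j,f_j\in V$ with $\|Pe_j\|_{V'}=\|P^*f_j\|_{V'}=1/s_j$ and
\[
\Big\|P^{-1}-\sum_js_j\scal{\cdot}{f_j}e_j\Big\|\le C .
\]
We apply Lemma \ref{lem:approx} to $e_j$ at $\xi$ and to $f_j$ at $\bar\xi$. The errors are at most $e^{CR}/s_j$. Hence replacing $e_j,f_j$ by $\tilde e_j,\tilde f_j$ changes the sum by an operator of norm at most $e^{CR}$. We put
\[
K=\sum_js_j\scal{\cdot}{J(\bar\xi)\tilde f_j}\,J(\xi)\tilde e_j .
\]
Then $\|B\|\le e^{CR}$. The complex conjugate of $\tilde f_j$ extends holomorphically by reflection, and Cauchy's estimates on a smaller neighbourhood give the bound for $k$.

Finally, Lemma \ref{lem:obs} at $\xi$ and at $\bar\xi$ gives
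\[
\|P^{-1}\|\le CR\big(\|J(\xi)P^{-1}\|+1\big),\qquad\|J(\xi)P^{-1}\|=\|P(\bar\xi)^{-1}J(\xi)^*\|\le CR\big(\|\Gamma\|+R\big).
\]
Thus $M\le CR^3(1+\|\Gamma\|)$, and the lower bound for $\|K\|$ follows for large $C_1$.
\end{proof}

For $L\in\NN$ let $\mathcal Q_L$ be the set of non-zero functions $q_1\pm q_2$, where each $q_i$ has the form $(z/r)^\alpha E$ with $|\alpha|\le L$ and $E\in\mathcal E_0$. These functions act on $L_2$ by multiplication and are uniformly bounded.

\begin{lemma}\label{lem:trace}
There is $L=L(R)\le CR$ such that \eqref{eq:large} implies $|\tr(qKqK)|\ge M^2e^{-CR}$ for some $q\in\mathcal Q_L$.
\end{lemma}
\begin{proof}
Let $\Omega=G\times G$. Some entry of $k/M$ has supremum at least $e^{-CR}$ on $\Omega$, and all entries are bounded by $e^{CR}$ in the complex neighbourhood. By (A2), for a larger $C$ the set where $|k(z,z')|\le Me^{-CR}$ has measure less than $|\Omega|/3$. The same holds for $k(z',z)$. Therefore
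\[
|k(z,z')|\,|k(z',z)|\ge M^2e^{-CR}
\]
on at least a third of $\Omega$.

For complex matrices $X,Y$ we have $\sum_{E,E'\in\mathcal E_0}|\tr(EXE'Y)|\ge c|X||Y|$. Indeed, if the left-hand side vanishes, then $(u^TXv)(v^TYu)=0$ for all real vectors $u,v$. This is a product of two polynomials, so $X=0$ or $Y=0$, and the inequality follows by compactness. Consequently there are $E,E'\in\mathcal E_0$ such that
\[
f(z,z')=M^{-2}\tr\big(Ek(z,z')E'k(z',z)\big)
\]
satisfies $\|f\|_{L_2(\Omega)}\ge e^{-CR}$. Moreover $|f|\le e^{CR}$ in a fixed complex neighbourhood of $\overline\Omega$.

By (A3) there is a polynomial $p$ of degree at most $L\le CR$ with $\|f-p\|\le\|f\|/2$. Then $|\int f\bar p|\ge\|f\|^2/2$ and $\|p\|\le2\|f\|$. Expanding $p$ in Legendre polynomials on a cube in $\Omega$, we see that the moduli of its coefficients in the basis $(z/r)^\alpha(z'/r)^{\alpha'}$ add up to at most $C^{L+1}\|p\|$. Hence for some $|\alpha|,|\alpha'|\le L$
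\[
\Big|\int_\Omega f(z,z')(z/r)^\alpha(z'/r)^{\alpha'}\,\dd z\,\dd z'\Big|\ge e^{-CR}.
\]
The integral equals $M^{-2}\tr(q_1Kq_2K)$ with $q_1=(z/r)^\alpha E$ and $q_2=(z/r)^{\alpha'}E'$. The assertion follows by polarisation.
\end{proof}

\begin{lemma}\label{lem:zeros}
Let $H=2N\log M$. There are $\delta=e^{-CR}$ and $\rho=e^{CR}H^{1/2}/M\le\delta/2$ such that \eqref{eq:large} has the following consequences for the set $Z_q$ of those $t\in\CC$ for which $P+tJ(\bar\xi)^*qJ(\xi)$ is not invertible.
\begin{enumerate}
\item For every $q\in\mathcal Q_L$ the set $Z_q$ has at most $2H$ points with $|t|\le\delta$.
\item For some $q\in\mathcal Q_L$ it has a point with $|t|\le\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
The operator in question is invertible if and only if $I+tq\Gamma$ is. We choose $\delta$ such that $\|tqB\|\le1/2$ for $|t|\le2\delta$. In this disc $Z_q$ is the zero set of
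\[
\Delta_q(t)=\det\big(I+t(I+tqB)^{-1}qK\big).
\]
We have $\Delta_q(0)=1$ and $|\Delta_q|\le(1+Me^{CR})^N\le e^H$. So (1) follows from Jensen's formula.

Now let $q$ be as in Lemma \ref{lem:trace}. The coefficient of $t^2$ in $\log\Delta_q(t)$ is
\[
c_2=-\tfrac12\tr(qKqK)-\tr(qBqK).
\]
The last term has modulus at most $Me^{CR}$, so that $|c_2|\ge M^2e^{-CR}$. If $\Delta_q$ has no zero in $|t|\le\rho$, then $\Re\log\Delta_q\le H$ there, and the Borel--Carath\'eodory inequality gives $|c_2|\le2H/\rho^2$. This is impossible when the constant in $\rho$ is large enough. Afterwards we choose $C_1$ so large that $\rho\le\delta/2$.
\end{proof}

\subsection{Averaging over the coefficients}
We put $m(\xi,\omega)=\|P(\xi,\omega)^{-1}\|$ if the inverse exists, and $m(\xi,\omega)=0$ otherwise.

\begin{lemma}\label{lem:wegner}
For $1\le|\xi|\le R$ and $M\ge2$ we have
\[
\mathbb P\{M\le m(\xi,\omega)\le8M\}\le e^{CR}(\log M)^2\cdot
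\begin{cases}M^{-1}&\text{in case (E),}\\|\Im\xi^2|^{-1}M^{-2}&\text{in case (S).}\end{cases}
\]
\end{lemma}
\begin{proof}
For $M\le e^{C_1R}$ there is nothing to prove. Otherwise, for $q=q_1\pm q_2\in\mathcal Q_L$ let $\mathcal B_q$ be the closed set of $\theta$ for which \eqref{eq:large} holds and $Z_q$ meets the disc $|t|\le\rho$. By Lemma \ref{lem:zeros} these sets cover the event. There are at most $CR^{2n}$ of them, so it suffices to estimate one.

\emph{Case (E).} The substitution $\mathbf a_\theta\mapsto\mathbf a_\theta+tq$, $t\in\RR$, moves $\theta$ along a line in a coordinate space of dimension at most two. It changes $P$ by $tJ(\bar\xi)^*qJ(\xi)$. We fix such a line and cover the bounded set of admissible $t$ by $e^{CR}$ pieces of diameter $\delta/2$.

Suppose that a piece contains a point $t_0$ of $\mathcal B_q$. Every point of $\mathcal B_q$ in this piece lies within distance $\rho$ of a complex $t$ at which the operator is not invertible. Such a $t$ satisfies $|t-t_0|\le\delta$. By Lemma \ref{lem:zeros}(1), applied at $t_0$, there are at most $2H$ of them. Thus $\mathcal B_q$ meets the line in a set of length at most $e^{CR}H\rho$. Fubini's theorem gives $\mathbb P(\mathcal B_q)\le e^{CR}H^{3/2}/M$.

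\emph{Case (S).} We add $t'q$ to the $yy$-entry of $\mathbf a_\theta$ and $t''q$ to $a_\theta$, where $t',t''\in\RR$. This moves $\theta$ in a plane and changes $P$ by $tq$ with the \emph{complex} number $t=\xi^2t'+t''$. The admissible $t$ form a set of diameter at most $CR^2$. The same covering argument shows that those belonging to $\mathcal B_q$ have area at most $e^{CR}H\rho^2$. The Jacobian of $(t',t'')\mapsto t$ is $|\Im\xi^2|$, so $\mathbb P(\mathcal B_q)\le e^{CR}|\Im\xi^2|^{-1}H^2/M^2$.
\end{proof}

\begin{theorem}\label{th:bound}
For $\theta$ and $\omega$ as in Theorem \ref{th:main} there are $C_0$, $j_0$ and $R_j\in[2^j,2^{j+1}]$ such that $P(\xi)$ is invertible and
\begin{equation}\label{eq:bound}
\|P(\xi)^{-1}\|\le e^{C_0R_j}\qquad\text{for }\Im\xi=R_j,\ j\ge j_0 .
\end{equation}
\end{theorem}
\begin{proof}
In case (E) we fix $\omega$ and put $m^*(\xi)=m(\xi,\omega)$. Summing Lemma \ref{lem:wegner} over dyadic $M$ gives $\mathbb E\,m^*(\xi)^{1/4}\le e^{CR}$ for $1\le|\xi|\le R$.

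In case (S) we put $m^*(\xi)=\sup_{0\le\omega\le\omega_0}m(\xi,\omega)$. If $2M\le m(\xi,\omega)\le4M$ and $|\omega'^2-\omega^2|\le1/(8M)$, then $M\le m(\xi,\omega')\le8M$. A net of $CM$ frequencies therefore yields
\[
\mathbb P\{2M\le m(\xi,\omega)\le4M\text{ for some }\omega\le\omega_0\}\le e^{CR}|\Im\xi^2|^{-1}(\log M)^2/M .
\]
Since a probability is at most $1$, we may replace the right-hand side by its square root. Summing over dyadic $M$, we obtain $\mathbb E\,m^*(\xi)^{1/4}\le e^{CR}|\Im\xi^2|^{-1/2}$, which is locally integrable in $\xi$.

In both cases, Markov's inequality and the Borel--Cantelli lemma now show that almost surely
\begin{equation}\label{eq:area}
\int_{1\le|\xi|\le10\Lambda2^j}m^*(\xi)^{1/4}\,\dd\Re\xi\,\dd\Im\xi\le e^{C2^j}\qquad\text{for all large }j .
\end{equation}
We let $\omega_0$ run through $\NN$. In case (E), condition \eqref{eq:area} is jointly measurable in $(\theta,\omega)$, so Fubini's theorem also gives it for almost every $\theta$ at almost every $\omega$.

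It remains to deduce \eqref{eq:bound} from \eqref{eq:area} for fixed $\theta$ and $\omega$. Let $j$ be large and $\rho_j=2^{-j(n+1)}$. By Lemma \ref{lem:count} we can choose $R_j\in[2^j,2^{j+1}]$ at distance greater than $\rho_j$ from $\Im\xi$ for all $\xi\in\Xi$ with $|\xi|\le10\Lambda2^j$. Let $\Im\xi=R_j$ and $|\Re\xi|\le\Lambda(1+R_j)$. Then $\|P(\cdot)^{-1}\|^{1/4}$ is subharmonic in the disc of radius $\rho_j$ about $\xi$. By \eqref{eq:area} its value at $\xi$ is at most $\rho_j^{-2}e^{C2^j}$. On the rest of the line we use \eqref{eq:sector}.
\end{proof}

\subsection{Proof of Theorems \ref{th:main} and \ref{th:baire}}
The passage from a bound for $P(\xi)^{-1}$ to the expansion follows classical lines, cf.\ \cite{AN,KS}. Let $u$ be a solution on $(0,\infty)\times G$ with $e^{-\beta y}u\in H^1$. We may assume that $\beta>0$ and that $\Xi$ does not meet the line $\Im\xi=-\beta$. Let $0<\eta\le1$, and let $\chi$ be smooth with $\chi=0$ near $(-\infty,0]$ and $\chi=1$ on $[\eta,\infty)$. Then
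\[
(\mathfrak a-\omega^2)[\chi u,\varphi]=\int\chi'\big(\scal{\mathbf aD_1u}{D\varphi}-\scal{\mathbf aDu}{D_1\varphi}\big)\,\dd x=\int\scal{f(y)}{\varphi(y)}\,\dd y,
\]
where the term containing $\partial_y\varphi$ has been integrated by parts. Here $f\in L_2(\RR;V')$ is supported in $[0,\eta]$ and has norm at most $C_\eta\|u\|_{H^1((0,1)\times G)}$. With the entire function $\hat f(\xi)=\int e^{-i\xi y}f\,\dd y$ we obtain
\begin{equation}\label{eq:inverse}
\chi u=\frac1{2\pi}\int_{\Im\xi=-\beta}e^{i\xi y}P(\xi)^{-1}\hat f(\xi)\,\dd\xi .
\end{equation}

\begin{lemma}\label{lem:M1}
The bound \eqref{eq:bound} implies (M1).
\end{lemma}
\begin{proof}
Take $\eta=1$. By \eqref{eq:sector} we may move the line in \eqref{eq:inverse} to $\Im\xi=R_j$. The residues give modes $U_\xi$ which do not depend on $j$, and we put $U_\xi=0$ for $\Im\xi<-\beta$. Let $w_j$ be the integral over the new line. By \eqref{eq:sector} and \eqref{eq:bound}, on this line $v=P(\xi)^{-1}\hat f(\xi)$ satisfies
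\[
\|v\|_V+|\xi|\,\|v\|\le CR_je^{C_0R_j}\|\hat f(\xi)\|_{V'} .
\]
Parseval's identity then gives
\[
\|e^{R_jy}w_j\|+\|e^{R_jy}\nabla w_j\|\le CR_je^{(C_0+1)R_j}\|u\|_{H^1((0,1)\times G)},
\]
which implies (M1) for a suitable $y_0\ge1$.
\end{proof}

\begin{lemma}\label{lem:M23}
Let the coefficients be smooth, and suppose that $\|P(\xi)^{-1}\|\le R^R$ on the line $\Im\xi=R$ for an unbounded set of $R>0$. Then (M2) and (M3) hold.
\end{lemma}
\begin{proof}
Note that \eqref{eq:sector} and Lemma \ref{lem:count} do not use analyticity. The set
\[
S=\{\xi:\Im\xi\ge0,\ |\Re\xi|\le\Lambda(1+\Im\xi)\}
\]
lies in a sector of opening less than $\pi$. Suppose that a function is holomorphic on $S$, bounded on $\partial S$ and bounded by $CR^R$ on the given lines. Then it is bounded on $S$. To see this, multiply it by $\exp(-\epsilon(1-i\xi)^\gamma)$ with $\gamma>1$ close to $1$, apply the maximum principle and let $\epsilon\to0$.

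Let $u$ be as in (M2). Then the Fourier transform $P(\xi)^{-1}\hat f(\xi)$ of $\chi u$ is entire. By \eqref{eq:sector} and the preceding remark, $e^{i\eta\xi}P(\xi)^{-1}\hat f(\xi)$ is bounded in the upper half-plane. The Paley--Wiener theorem gives $u=0$ for $y>\eta$. Since $\eta$ is arbitrary, (M2) follows.

Let $g\in L_2(G)$ be orthogonal to one of the two families of traces in (M3), and put $F(\xi)=\scal{P(\xi)^{-1}g}{g}$. The coefficients of the principal part of $P(\xi)^{-1}g$ at a pole $\xi_0$ are the traces of the modes $\operatorname{Res}_{\xi_0}e^{i\xi y}(\xi-\xi_0)^lP(\xi)^{-1}g$, $l\ge0$. Hence $F$ has no poles in the open upper half-plane. As $F(\bar\xi)=\overline{F(\xi)}$, all its poles are real. For the first family there are none. For the outgoing family there are finitely many, they are simple, and the residue at such a pole $\xi_l$ is
\[
r_l=\sum_{k:\ \mu_k(\xi_l)=\omega^2}\frac{\|\Pi_k(\xi_l)g\|^2}{\mu_k'(\xi_l)}\le0 .
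\]
The entire function $F-\sum_lr_l/(\xi-\xi_l)$ is bounded by the first part of the proof. By \eqref{eq:sector} we have $F(\xi)=O(\xi^{-2})$ on the real axis. So this entire function vanishes and $\sum_lr_l=0$. It follows that all $r_l$ vanish and $F=0$. But if $g\ne0$, then \eqref{eq:sector} gives $F(\xi)>0$ for large real $\xi$. Thus $g=0$.
\end{proof}

Theorem \ref{th:main} follows from Theorem \ref{th:bound} and Lemmas \ref{lem:M1} and \ref{lem:M23}.

To prove Theorem \ref{th:baire}, let $I_l=[0,l]$ in case (S), and let $I_l$ consist of the given frequency in case (E). Let $\mathcal U_l$ be the set of admissible smooth coefficients such that for each $\omega\in I_l$ there is $R>l$ with $\|P(\xi,\omega)^{-1}\|<R^R$ on the segment $\Im\xi=R$, $|\Re\xi|\le R^2$. By compactness of $I_l$ and of the segments, $\mathcal U_l$ is open. It is dense by Theorem \ref{th:bound}, because polynomials are dense in $C^\infty(\overline G)$ and $\varepsilon$ may be taken arbitrarily small. By \eqref{eq:sector}, Lemma \ref{lem:M23} applies to all coefficients in $\bigcap_l\mathcal U_l$. \qed

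\section{A waveguide with incomplete modes}
\subsection{A solution in the plane}
We start from a suitably normalised parabolic cylinder function. The proof of the next lemma is given in the appendix.

\begin{lemma}\label{lem:ode}
There are an entire function $\phi(\nu,s)$ and absolute constants $C,\kappa>0$ such that $-\partial_s^2\phi+s^2\phi=(2\nu+1)\phi$ and, for all $\nu\in\CC$,
\[
|\phi(\nu,s)|\le Ce^{\kappa|\nu|}W(s),\qquad W(s)=\begin{cases}e^{-s^2/4},&s\le0,\\e^{s^2},&s\ge0.\end{cases}
\]
Moreover $\phi(\nu,\cdot)\ne0$ unless $\nu$ is a negative odd integer.
\end{lemma}

We fix $b=\sqrt{24\kappa}$.

\begin{lemma}\label{lem:plane}
There is $c>0$ such that for every $\lambda\in\RR$ the equation
\begin{equation}\label{eq:plane}
-\partial_y^2w-(\partial_s-b\partial_y)^2w+s^2w=\lambda w
\end{equation}
has a smooth solution $w\ne0$ on $\RR^2$ with $|w|\le Ce^{-c(y^2+s^2)}$ for $y\ge0$, and with $|w|\le Ce^{-cs^2}$ locally uniformly in $y\in\RR$.
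\end{lemma}
\begin{proof}
We define
\[
U(t,s)=\int_\RR e^{i\xi t-2\kappa\xi^2}\phi\Big(\frac{\lambda-1-\xi^2}{2},s\Big)\,\dd\xi .
\]
Then $U\ne0$ and $-\partial_t^2U-\partial_s^2U+s^2U=\lambda U$. For $\xi=\xi_1+i\xi_2$ the integrand is bounded by $C_\lambda W(s)\exp(-\xi_2t-\kappa\xi_1^2+3\kappa\xi_2^2)$. Moving the line of integration to $\xi_2=t/(6\kappa)$ we obtain
\[
|U(t,s)|\le C_\lambda\,e^{-t^2/(12\kappa)}W(s).
\]
The function $w(y,s)=U(y+bs,s)$ solves \eqref{eq:plane}. For $s\le0$ both estimates follow because $(y+bs)^2/(12\kappa)+s^2/4$ is a positive definite quadratic form. For $s\ge0$ they follow from
\[
\frac{(y+bs)^2}{12\kappa}-s^2=\frac{y^2+2bys}{12\kappa}+s^2 .\qedhere
\]
\end{proof}

\subsection{The cross-section}
Let $\mathcal N$ be the quotient of $\RR\times(\RR/2\pi\ZZ)^2$ by the map $(s,\sigma,\tau)\mapsto(s+1,\sigma,\tau+\sigma)$. This is the Heisenberg nilmanifold. The measure $\dd s\,\dd\sigma\,\dd\tau$ and the divergence-free vector fields
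\[
X=\partial_s,\qquad Y=\partial_\sigma+s\partial_\tau,\qquad T=\partial_\tau
\]
descend to $\mathcal N$. On $\RR\times\mathcal N$ we consider the real, formally self-adjoint elliptic operator
\[
A_{\mathcal N}=-\partial_y^2-(X-b\partial_y)^2-Y^2-T^2 .
\]
With $w$ as in Lemma \ref{lem:plane} we put
\begin{equation}\label{eq:wb}
u_{\mathcal N}(y,s,\sigma,\tau)=\sum_{j\in\ZZ}w(y,s+j)\,e^{i(\tau+j\sigma)} .
\end{equation}
The series converges locally uniformly and defines a function on $\RR\times\mathcal N$. It is not zero, as its Fourier coefficients in $\sigma$ show. On the $j$-th term $Y$ acts as $i(s+j)$ and $T$ acts as $i$. Therefore
\begin{equation}\label{eq:nil}
A_{\mathcal N}u_{\mathcal N}=(\lambda+1)u_{\mathcal N} .
\end{equation}
By Lemma \ref{lem:plane} and interior elliptic estimates, $u_{\mathcal N}$ and all its derivatives are $O(e^{-cy^2})$ as $y\to+\infty$, with a smaller $c>0$ independent of $\lambda$. Equation \eqref{eq:plane} is invariant under $(y,s)\mapsto(-y,-s)$. Hence \eqref{eq:nil} also has a non-zero solution with this decay as $y\to-\infty$.

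\begin{lemma}\label{lem:embed}
For $n\ge4$ there are a ball $\mathbb B\subseteq\RR^{n-3}$ and a volume-preserving real-analytic embedding $\Phi:\mathcal N\times\overline{\mathbb B}\to\RR^n$.
\end{lemma}
\begin{proof}
The manifold $\mathcal N$ is obtained by $0$-surgery on the Whitehead link and embeds smoothly in $S^4$, hence in $\RR^4$; see \cite{CH} and the list of Nil manifolds in \cite{BB}. We approximate the coordinate functions in $C^1$ by finite sums of eigenfunctions of $X^2+Y^2+T^2$. This gives an analytic embedding $\iota$, which has an analytic unit normal $\mathbf n$.

Let $\mathfrak j(p,t)>0$ be the Jacobian of $(p,t)\mapsto\iota(p)+t\mathbf n(p)$ for small $|t|$. We define the analytic function $t(p,\varrho)$ by $\int_0^{t(p,\varrho)}\mathfrak j(p,t')\,\dd t'=\varrho$. For $(\varrho,\zeta)$ in a small ball in $\RR\times\RR^{n-4}$ we take
\[
\Phi(p,\varrho,\zeta)=\big(\iota(p)+t(p,\varrho)\mathbf n(p),\,\zeta\big).\qedhere
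\]
\end{proof}

\subsection{Proof of Theorem \ref{th:example}}
Let $G=\Phi(\mathcal N\times\mathbb B)$. This set is connected and has real-analytic boundary. Since $\Phi$ preserves volume, it transforms
\[
\int_{\RR\times\mathcal N\times\mathbb B}|\partial_yu|^2+|(X-b\partial_y)u|^2+|Yu|^2+|Tu|^2+|\nabla_{\mathbb B}u|^2
\]
into a form \eqref{eq:form} with $a=0$ and a real-analytic, real symmetric, positive definite matrix $\mathbf a(z)$. Let $\psi$ be the first Dirichlet or Neumann eigenfunction of $\mathbb B$, according to the boundary condition, and let $\lambda_1$ be its eigenvalue. Given $\omega$ we choose $\lambda=\omega^2-1-\lambda_1$. Then $u=u_{\mathcal N}\psi$ proves assertion (1). All terms of the asymptotic expansion of $u$ vanish, so (M1) fails together with (M2).

For (2) let $\mathcal S$ be the space of smooth solutions of \eqref{eq:nil} on $\RR\times\mathcal N$ which, with all derivatives, decay faster than every exponential as $y\to-\infty$. It is non-trivial and invariant under $\partial_y$. It contains no eigenvector of $\partial_y$, so it has infinite dimension.

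We choose $\beta>0$ such that the pencil of \eqref{eq:nil} has no eigenvalue on the line $\Im\xi=\beta$. The Dirichlet problem for \eqref{eq:nil} on $(0,\infty)\times\mathcal N$ is then Fredholm in $e^{-\beta y}H^2$, cf.\ \cite{LM,NP}. Hence there is a subspace $\mathcal S_0\subseteq\mathcal S$ of finite codimension with the following property. For $v\in\mathcal S_0$ there is a solution $v^+\in e^{-\beta y}H^2$ on $y>0$, depending linearly on $v$, with $v^+(0,\cdot)=v(0,\cdot)$. By elliptic regularity $v^+$ is smooth up to $y=0$.

Let $\tilde v=v$ for $y<0$ and $\tilde v=v^+$ for $y>0$. Then
\[
(A_{\mathcal N}-\lambda-1)\tilde v=\delta_{y=0}\otimes g\qquad\text{with }g\in C^\infty(\mathcal N).
\]
The linear map $v\mapsto g$ is injective. Indeed, if $g=0$, then $\tilde v$ is a square integrable solution on the whole cylinder. Its Fourier transform in $y$ is supported in the discrete set of real eigenvalues of the pencil, so $\tilde v=0$.

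Finally, let $U$ be any mode on $\RR\times G$ with $\Im\xi\ge0$. It grows at most polynomially as $y\to+\infty$ and at most exponentially as $y\to-\infty$. We may therefore use $U$ as a test function for $\tilde v\psi$, and $\tilde v\psi$ as a test function for $U$. This gives
\[
\scal{g\psi}{U(0,\cdot)}=(\mathfrak a-\omega^2)[\tilde v\psi,U]=0 .
\]
The functions $g\psi$ form a space of infinite dimension, which proves (2). \qed

\begin{remark}
The assumption $d\ge5$ is used only in Lemma \ref{lem:embed}. If closed cross-sections are admitted, then $\RR\times\mathcal N$ is an example with $d=4$. Omitting the factor $e^{i\tau}$ in \eqref{eq:wb} gives a solution of Gaussian decay for a Schr\"odinger operator with constant magnetic field on a flat cylinder $\RR\times\mathbb T^2$.
\end{remark}

\section{Appendix}
\subsection{Proof of Lemma \ref{lem:obs}}
In case (S) the assertion follows from \eqref{eq:garding}. In case (E) we write $v=(v_1,v')$, where $v_1$ is the axial component, and we put $\ell=\|D(\xi)v\|$. Up to constant factors, the components of $D(\xi)v$ are $i\xi v_1$, $i\xi v'+\nabla_zv_1$ and the plane strain $e(v')$. Since $|\xi|\ge1$, the first gives $\|v_1\|\le C\ell$, and the second then gives $\|v'\|_{H^{-1}(G)}\le C\ell$. By Korn's inequality in $G$ and the compactness of $H^1(G)\subseteq L_2(G)$ we have
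\[
\|v'\|_{H^1(G)}\le C\big(\|e(v')\|+\|v'\|_{H^{-1}(G)}\big)\le C\ell .
\]
Using the second component once more, we obtain $\|\nabla_zv_1\|\le CR\ell$. \qed

\subsection{Proof of Lemma \ref{lem:ode}}
Here $\Gamma$ denotes Euler's function. With the principal branch of $t^\nu$ we define
\[
\phi(\nu,s)=\frac{e^{s^2/2}\,g(s)}{\Gamma(\frac{\nu+1}2)},\qquad g(s)=\int_{\Re t=t_0}e^{t^2+2st}\,t^\nu\,\dd t .
\]
The integral does not depend on $t_0>0$. It is not identically zero in $s$, by the injectivity of the Fourier transform. An integration by parts gives $g''+2sg'=-2(\nu+1)g$, which is equivalent to the differential equation for $\phi$.

Let $\varrho=(1+|\nu|)^{1/2}$. Stirling's formula and the reflection formula give
\[
\big|\Gamma\big(\tfrac{\nu+1}2\big)\big|^{-1}\le Ce^{C|\nu|}\varrho^{-\Re\nu}.
\]
For $t=\varrho+\zeta+i\eta$ with $\zeta\ge0$ we have $1\le|t|/\varrho\le1+(\zeta+|\eta|)/\varrho$, and hence
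\[
|t^\nu|\le\varrho^{\Re\nu}\,e^{\pi|\nu|/2}\,e^{\varrho(\zeta+|\eta|)} .
\]
For $s\le0$ we take $\zeta=|s|$. Then $|e^{t^2+2st}|=e^{\varrho^2-\eta^2-s^2}$, and integration in $\eta$ gives
\[
|\phi|\le Ce^{C|\nu|}e^{-s^2/2+\varrho|s|}\le Ce^{C|\nu|}e^{\varrho^2}e^{-s^2/4}.
\]
For $s\ge0$ we take $\zeta=0$. Then $|e^{t^2+2st}|=e^{\varrho^2-\eta^2+2s\varrho}$, and
\[
|\phi|\le Ce^{C|\nu|}e^{s^2/2+2s\varrho}\le Ce^{C|\nu|}e^{2\varrho^2}e^{s^2}.
\]
Since $\varrho^2=1+|\nu|$, the lemma follows. \qed

\end{document}
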